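\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\HD}{\mathfrak{D}}
\newcommand{\fs}{\mathfrak{s}}

\begin{document}

\title{Small gaps in the spectrum of tori: sharp thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scale at which the number of small gaps between the first $N$ Laplace eigenvalues of a generic flat torus ceases to be Poissonian. For almost all flat tori the answer is a necessary and sufficient convergence criterion, which places the threshold at $\log N(\log\log N)^{2+o(1)}/N$. For almost all rectangular tori the threshold is $(\log N)^{\kappa+o(1)}/N$ with $\kappa=2.952\ldots$
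\end{abstract}

\maketitle

\section{Introduction}

At what scale do the values of a random positive binary quadratic form stop behaving like random numbers? These values are the Laplace eigenvalues of a flat torus, for which the Berry--Tabor conjecture predicts Poisson statistics at the scale of the mean spacing. We follow the pair correlation to smaller and smaller scales and locate the point where the prediction breaks down.

We adopt the notation of Blomer and Radziwi\l\l{} \cite{BR}. For $\bm\alpha$ in $\mathcal D=\{0\le\alpha_2\le\alpha_1\le\alpha_3\}$ with $\alpha_1>0$, let $0<\Lambda_1\le\Lambda_2\le\ldots$ be the numbers
\[
\frac{\pi(\alpha_1m^2+\alpha_2mn+\alpha_3n^2)}{\sqrt{4\alpha_1\alpha_3-\alpha_2^2}},\qquad (m,n)\in(\Z^2\setminus\{0\})/\pm1 .
\]
Their mean spacing is one. Put
\[
P(\bm\alpha,N,I)=\frac1N\#\{(j,k)\mid \Lambda_j,\Lambda_k\le N,\ j\ne k,\ \Lambda_j-\Lambda_k\in I\}.
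\]
The Poisson prediction is
\begin{equation}\label{asymp}
P(\bm\alpha,N,[0,\Delta])=(1+o(1))\Delta,\qquad N\to\infty .
\end{equation}
For fixed $\Delta$ this was proved by Sarnak \cite{Sa} for almost all $\bm\alpha$, and by Eskin, Margulis and Mozes \cite{EMM} under a diophantine condition; see \cite{LMW} for an effective version. By \cite[Theorem 1]{BR}, almost all $\bm\alpha$ satisfy \eqref{asymp} uniformly in $N^{-1+\eta}\le\Delta\le N^{-\eta}$, for any $\eta>0$. Our first theorem replaces $N^{\eta}$ by the exact condition.

\begin{theorem}\label{thm1}
Let $\Psi:[1,\infty)\to[3,\infty)$ be non-decreasing, and consider the series
\begin{equation}\label{series}
\sum_{N\ge1}\frac{\log\Psi(N)}{N\Psi(N)} .
\end{equation}
If it converges, then almost all $\bm\alpha\in\mathcal D$ satisfy \eqref{asymp} uniformly in $\Psi(N)/N\le\Delta\le1$. If it diverges, then for $\Delta=\Psi(N)/N$ almost all $\bm\alpha\in\mathcal D$ satisfy
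\begin{equation}\label{fail}
\limsup_{N\to\infty}\Delta^{-1}P(\bm\alpha,N,[0,\Delta])=\infty .
\end{equation}
\end{theorem}

For instance, $\Psi(N)=\log N(\log\log N)^{b}$ is permissible precisely when $b>2$. The proof also shows that \eqref{asymp} holds locally in measure as soon as $N\Delta\to\infty$ and $\Delta\le 1$; see \eqref{exc}.

Rectangular tori form a null set, and they turn out to have a different threshold. For $\alpha>0$ let the $\Lambda_j$ be the numbers $\pi(\alpha m^2+n^2)/(4\sqrt\alpha)$ with $m>0$, $n\ge0$, and define $P(\alpha,N,I)$ as before. By \cite[Theorem 2]{BR}, almost all $\alpha$ satisfy \eqref{asymp} for $N^{-1+\eta}\le\Delta\ll1$. It is remarked there, without proof, that $\Delta=(\log N)^A/N$ can be reached for some large $A$. We find the critical exponent.

\begin{theorem}\label{thm2}
Let
\[
\kappa=\min_{1<s\le2}\frac{2^{s+1}-2s-1}{s-1}=2.952\ldots
\]
If $A>\kappa$, then almost all $\alpha>0$ satisfy \eqref{asymp} uniformly in $(\log N)^A/N\le\Delta\le1$. If $0<A<\kappa$, then almost all $\alpha>0$ satisfy \eqref{fail} for $\Delta=(\log N)^A/N$.
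\end{theorem}

We do not decide the case $A=\kappa$. In both theorems the failure is caused by rare clusters. A very small gap produces many others through multiples of lattice vectors, and in the rectangular case also through the factorizations of two integers with unusually many divisors. The mere existence of small gaps is a different question, studied for rectangles in \cite{BBRR,AEM}. There the threshold is conjectured in \cite{AEM} to be $(\log N)^{0.172\ldots}/N$.

The proof of Theorem \ref{thm1} is geometric. In the Klein model, the forms for which two given eigenvalues coincide make up a line, and these lines are well spaced. We use the high-low method, which goes back to Roth's work on Heilbronn's problem (see \cite{CPZ}). A second moment bound would lose a factor $\log\Psi$ in \eqref{series}. We therefore prove, for our lines, a version without $\eps$-loss of the Szemer\'edi--Trotter bound of Guth, Solomon and Wang \cite{GSW}, from whom we take the idea of cutting tubes into short segments.

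For Theorem \ref{thm2} we use, as in \cite{BR}, the method of Matom\"aki and Radziwi\l\l{} \cite{MR}. Atypical integers are controlled by a sieve majorant, and we need a mean value estimate for sparse coefficients; both devices are in the spirit of \cite{MR2,Te}. The main difficulty is that one would like to remove from a Dirichlet polynomial a factor of length about $(\log N)^{2.1}$, while a positive proportion of integers have no prime factor that small. We simulate such a factor by deleting some larger primes and duplicating others. The required relations among the primes come from a variant of the argument of Maier and Tenenbaum \cite{MT} on close divisors.

Throughout, $c$ and $C$ denote small and large positive constants which may change from line to line.

\section{Proof of Theorem \ref{thm1}}

\subsection{A family of lines}
Identify $\Z^2$ with $\Z[i]$. The normalized forms are
\[
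Q_z(x)=\frac{|x|^2+\Re(\bar zx^2)}{D(z)},\qquad D(z)=\frac2\pi\sqrt{1-|z|^2},\qquad |z|<1 .
\]
It suffices to treat almost all $z$ in a disc $\cC=\{|z|\le r_0\}$ with $r_0<1$, on which all constants may depend. The quantity $R_z(N,\Delta)=NP(\bm\alpha,N,[0,\Delta])$ is a quarter of the number of pairs of non-zero $x\ne\pm y$ with $Q_z(x)\le N$ and $0\le Q_z(x)-Q_z(y)\le\Delta$. If $u=x-y$ and $v=x+y$ have arguments $\phi$ and $\psi$, then
\[
Q_z(x)-Q_z(y)=\frac{|u||v|}{D(z)}\,\ell_{u,v}(z),\qquad \ell_{u,v}(z)=\cos(\phi-\psi)+\Re(\bar ze^{i(\phi+\psi)}).
\]
A \emph{line} is a function $\ell(z)=\ell(0)+\Re(\bar ze^{i\theta})$ up to sign; when a sign is needed we take $0\le\theta<\pi$. Put $d(\ell,\ell')=\min_\pm\max_{|z|\le1}|\ell(z)\pm\ell'(z)|$. Let $\cL(U,V)$ be the set of lines $\ell_{u,v}$ with $0<|u|\le U$, $0<|v|\le V$ and $|\ell_{u,v}(0)|\le(1+r_0)/2$. Lines violating the last condition satisfy $|\ell|\gg1$ on $\cC$. We always assume $U,V\ge2$ and $\max(U,V)\le\min(U,V)^2$.

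On $\cL(U,V)$ a line determines the unordered pair $\{\phi,\psi\}$ modulo $\pi$, and this correspondence is bi-Lipschitz. Distinct directions of lattice vectors of length at most $U$ differ by at least $U^{-2}$. Hence a $d$-ball of radius $\rho$ contains
\begin{equation}\label{ball}
\ll(1+\rho U^2)(1+\rho V^2)
\end{equation}
lines of $\cL(U,V)$, and distinct lines of $\cL(H,H)$ have distance $\gg H^{-2}$. For $H=\max(U,V)$ and $\ell\in\cL(H,H)$, a dyadic decomposition gives
\begin{equation}\label{energy}
\sum_{\substack{\ell'\in\cL(U,V)\\0<d(\ell,\ell')\le\rho}}\frac1{d(\ell,\ell')}\ll\rho U^2V^2+H^2\log H .
\end{equation}
If the strips $|\ell|\le\delta$ and $|\ell'|\le\delta'$ meet at angle $\gamma\le\pi/2$ inside $|z|\le C$, then $d(\ell,\ell')\ll\gamma+\delta+\delta'$. Therefore
\begin{equation}\label{overlap}
\text{area}\{|z|\le C: |\ell(z)|\le\delta,\ |\ell'(z)|\le\delta'\}\ll\min\Big(\frac{\delta\delta'}{\gamma},\delta,\delta'\Big)\ll\frac{\delta\delta'}{d(\ell,\ell')} .
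\end{equation}
By \eqref{energy}, the sum of these areas over distinct $\ell\in\cL(U,V)$ and $\ell'\in\cL(U',V')$ is
\begin{equation}\label{pairs}
\ll\delta (UV)^2\cdot\delta'(U'V')^2 .
\end{equation}

The following incidence estimate is proved in Section \ref{sec3}.

\begin{prop}\label{prop3}
Let $U\le V$. For $\ell\in\cL(U,V)$ let $w_\ell:\R\to[0,1]$ be measurable and supported in $[-1,1]$. For $\delta>0$ put $f_\delta(z)=\sum_\ell w_\ell(\ell(z)/\delta)$ and $\mu=\delta U^2V^2$.

{\rm (a)} There is a constant $C_0$ such that for $r\ge C_0(1+\mu)$ we have
\[
{\rm area}\{z\in\cC: f_\delta(z)>r\}\ll\frac{\mu^2}{r^3}+\frac1U .
\]

{\rm (b)} If $\delta'=2^J\delta\le1$ with $J\in\mathbb N$, then
\[
\int_{\cC}\Big|\frac{f_\delta}{\delta}-\frac{f_{\delta'}}{\delta'}\Big|^2\ll U^4V^4\Big(\frac1\mu+\frac{J^2}{U^2}+\delta'\Big).
\]
\end{prop}

\subsection{The convergent case}
Fix a small $\eps>0$ and write $K=N\Delta$. We show that for $3/N\le\Delta\le1$ we have
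\begin{equation}\label{exc}
\text{area}\{z\in\cC:|R_z(N,\Delta)-K|>\eps K\}\ll_\eps\frac{\log K}{K}+N^{-1/20}.
\end{equation}
This suffices. Indeed, let $N$ and $\Delta$ run through the powers of $1+\eps$ with $N\Delta\ge\Psi(N/2)/2$. The sum of the right hand side over $\Delta$ is $\ll\log\Psi(N/2)/\Psi(N/2)+N^{-1/30}$, and this is summable over $N$ if \eqref{series} converges. We conclude by the Borel--Cantelli lemma and the monotonicity of $R_z$ in both variables, letting $\eps\to0$ along a sequence.

Let $M=C\sqrt N$ be an upper bound for $|u|$ and $|v|$. We keep $M$ fixed when $N$ is changed by a factor at most $2$. The \emph{class} $(i,j,k,l)$ of a pair $(u,v)$ is defined by
\[
\tfrac12M<2^i|u|,\ 2^j|v|\le M,\qquad 2^k\le\gcd(u)<2^{k+1},\qquad 2^l\le\gcd(v)<2^{l+1},
\]
where $\gcd$ refers to the two coordinates. With a class we associate
\[
s=2^{i+j},\quad m=2^{k+l},\quad U=\frac M{2^{i+k}},\quad V=\frac M{2^{j+l}},\quad\delta=\frac{Cs\Delta}N,\quad\mu=\delta U^2V^2\asymp\frac K{sm^2}.
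\]
A pair in this class can only be counted if $|\ell_{u,v}(z)|\le\delta$. The class has $O(mU^2V^2)$ pairs, and each line comes from $O(m)$ of them. Let $B$ be a large constant, and write $R_z=R^\flat_z+R_z^\sharp$ according as $sm\le B$ or $sm>B$. Call a set \emph{exceptional} if its area is $O_{\eps,B}(K^{-1}\log K+N^{-1/20})$. We claim that for $3/N\le\Delta\le N^{3/4}$, outside an exceptional set,
\begin{equation}\label{sharp}
R_z^\sharp(N,\Delta)\ll B^{-1/20}K .
\end{equation}

A class contributes $O(m\mu)=O(K/(sm))$ to $\int_\cC R_z$. By Markov's inequality we may discard the classes with $sm>N^{1/10}$. For the others, $U,V\gg N^{2/5}$ and $\delta=o(1)$, so that only lines in $\cL(U,V)$ are relevant. Put $r=Km^{-1}(sm)^{-1/10}$, and note that $r/\mu\gg B^{9/10}$. If $r\ge2C_0$, then by Proposition \ref{prop3}(a) the class contributes $O(K(sm)^{-1/10})$ outside a set of area $O(K^{-1}(sm)^{-7/10}+N^{-2/5})$. Summed over the classes, this is acceptable.

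The classes with $r<2C_0$ satisfy $sm^2\gg K^{20/11}$, so their values of $\mu$ add up to $O(K^{-1/2})$. By \eqref{pairs}, outside a set of area $O(1/K)$ all their contributions come from a single line. Moreover, the strips of all classes with $ms^{1/4}>K/B$ have total area
\[
\ll\sum_{i,j}\frac Ks\cdot\frac{B^2s^{1/2}\log K}{K^2}\ll_B\frac{\log K}K ,
\]
and we remove them. A line determines the primitive parts of $u$ and $v$ up to sign and order, so for given $i,j$ it occurs in $O(1)$ classes. The single line therefore contributes $\ll\sum_{i,j}K/(Bs^{1/4})\ll K/B$. This proves \eqref{sharp}. We take $B=\eps^{-20}$.

To evaluate $R^\flat_z$, cover $\cC$ by $O_\eps(1)$ discs with centres $z_0\in\cC$ on which $Q_z/Q_{z_0}$ and $D(z)/D(z_0)$ lie between $(1+\eps)^{-1}$ and $1+\eps$. Define $F_z(N,\Delta)$ like $R_z^\flat(N,\Delta)$, but with the conditions $Q_{z_0}(x)\le N$ and $0\le|u||v|\ell_{u,v}(z)\le D(z_0)\Delta$. On such a disc, each of $F_z$ and $R^\flat_z$ is bounded by the other with both arguments multiplied by $1+\eps$. Up to a constant factor depending on $B$, the function $F_z(N,\Delta)$ is of the form $f_\delta(z)$, with $U=V=M$, $\delta=CB\Delta/N$ and weights $w_\ell$ independent of $\Delta$. Choose $\Delta'=2^J\Delta\asymp N^{2/3}$. By Proposition \ref{prop3}(b) and Chebyshev's inequality,
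\[
\Big|\frac{F_z(N,\Delta)}{\Delta}-\frac{F_z(N,\Delta')}{\Delta'}\Big|\le\eps N
\]
outside an exceptional set. The elementary estimate $\#\{\Lambda_j\le x\}=x+O(1+\sqrt x)$ gives $R_z(N,\Delta')\sim N\Delta'$ uniformly on $\cC$. All of this, and \eqref{sharp}, remains true if the arguments are multiplied by $(1+\eps)^{\pm1}$ or $(1+\eps)^{\pm2}$. Outside an exceptional set we thus obtain in turn $F_z(N,\Delta')=(1+O(\eps))N\Delta'$, then $F_z(N,\Delta)=(1+O(\eps))K$, and finally $R_z(N,\Delta)=(1+O(\eps))K$. This proves \eqref{exc}.

\subsection{The divergent case}
Let $N=4^h$, $K_h=\Psi(N)$ and $\delta_h=K_h/N^2$. The series $\sum_h K_h^{-1}\log K_h$ diverges, even when restricted to those $h$ with $K_h\le h^2$, and we use only these. Fix $\lambda\ge1$, and let $m_h\in[\lambda K_h,2\lambda K_h)$ be a power of $2$. For each of the $\asymp_\lambda\log K_h$ factorizations $m_h=m'm''$ put $U=c\sqrt N/m'$ and $V=c\sqrt N/m''$.

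Suppose that $|u|\le U$, $|v|\le V$ and $|\ell_{u,v}(z)|\le\delta_h$ with $z\in\cC$ and $h$ large. For $1\le a\le m'$ and $1\le b\le m''$ the two values $Q_z(bv\pm au)$ are at most $N$ and differ by at most $K_h/N$. Hence $R_z(N,K_h/N)\ge\lambda K_h/8$. Since $\lambda$ is arbitrary, it remains to show that almost every $z\in\cC$ lies in such strips for infinitely many $h$.

Let $\cB\subseteq\cC$ be a disc with centre $z_0$ and radius $\beta$. For each $h$ and each factorization, take the family of lines $\ell_{u,v}$ with $u,v$ primitive, $U/2<|u|\le U$, $V/2<|v|\le V$ and $|\ell_{u,v}(z_0)|\le\beta/2$. Note that
\begin{equation}\label{fixu}
\ell_{u,v}(z)=\Re\big(e^{-i\psi}(e^{i\phi}+ze^{-i\phi})\big),\qquad |e^{i\phi}+ze^{-i\phi}|\asymp1\quad(z\in\cC).
\end{equation}
Since primitive vectors equidistribute in sectors, the family has $\asymp\beta U^2V^2$ members for $h\ge h_0(\beta,\lambda)$. Let $S$ be the sum of the indicator functions of the strips $|\ell|\le\delta_h$ over all families with $h_0\le h\le h_1$, and let $\Sigma$ be the sum of $\delta_hU^2V^2$ over these families. Then $\int_\cB S\asymp\beta^2\Sigma$, and $\Sigma\to\infty$ as $h_1\to\infty$.

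We now bound $\int_\cB S^2$. A line occurs in at most two families for each $h$, and then $\delta_h\asymp4^{-h}/(\lambda|u||v|)$. As this decreases geometrically, pairs of equal lines contribute $O(\beta^2\Sigma)$. For distinct lines from families with parameters $(U,V)$ and $(U',V')$, assume $\max(U,V)\le\max(U',V')$ and fix $\ell$. We claim that the sum of $1/d(\ell,\ell')$, over those $\ell'$ whose strip meets the strip of $\ell$ within $\cB$, is $O(\beta(U'V')^2)$. For $d(\ell,\ell')\le\beta$ this follows from \eqref{energy}. If $d(\ell,\ell')\asymp\rho\ge\beta$, then with suitable signs $\theta'=\theta+O(\rho)$ and $\ell'(z_0)=\ell(z_0)+O(\beta\rho)$. These $\ell'$ lie in $O(1/\beta)$ balls of radius $\beta\rho$, so by \eqref{ball} there are $O(\beta\rho^2(U'V')^2)$ of them, if $h_0$ is large. The claim follows on summing over dyadic $\rho$.

By \eqref{overlap} we obtain $\int_\cB S^2\ll\beta^2(\Sigma+\Sigma^2)$. By Cauchy--Schwarz, $S>0$ on a subset of $\cB$ of area $\gg\beta^2$ when $h_1$ is large. This holds for all large $h_0$, so the limsup of the strips occupies a fixed positive proportion of every disc $\cB$. By the Lebesgue density theorem it has full measure. \qed

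\section{Proof of Proposition \ref{prop3}}\label{sec3}

Put $\delta_j=2^j\delta$ and $g_j=f_{\delta_j}-\frac12f_{\delta_{j+1}}$, so that
\begin{equation}\label{tele}
f_\delta=2^{-J}f_{\delta_J}+\sum_{0\le j<J}2^{-j}g_j .
\end{equation}
We have $g_j=\sum_\ell h_\ell(\ell/\delta_j)$, where $h_\ell(x)=w_\ell(x)-\frac12w_\ell(x/2)$ is bounded by $1$, is supported in $[-2,2]$ and has integral zero.

Let $1\le T\le1/\delta_j$ and $\rho=T\delta_j$. Cover $\cC$ by discs $\cB$ of radius $\rho$ with $\rho$-separated centres $z_\cB\in\cC$. On $\cB$ only the lines with $|\ell(z_\cB)|\le3\rho$ contribute to $g_j$. We assign to such a line the \emph{cell} $(\lfloor T\theta\rfloor,\lfloor\ell(z_\cB)/\delta_j\rfloor)\in\Z^2$. For any set $\cS$ of these lines we claim that
\begin{equation}\label{orth}
\int_\cB\Big|\sum_{\ell\in\cS}h_\ell(\ell/\delta_j)\Big|^2\ll\delta_j\rho\,\#\{(\ell,\ell')\in\cS^2\text{ with the same cell}\}.
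\end{equation}
Splitting $\cS$ in two, we may assume that all $\theta$ lie in an interval of length $\pi/2$. Majorize $\mathbf 1_\cB$ by a smooth bump $\chi$ supported on the doubled disc, and let $\gamma=|\theta-\theta'|$. Then
\[
\int\chi\, h_\ell(\ell/\delta_j)\,h_{\ell'}(\ell'/\delta_j)\ll\delta_j\rho\,(1+T\gamma)^{-3}.
\]
This is trivial if $T\gamma\le1$. Otherwise use $\ell,\ell'$ as coordinates and integrate by parts once in each. The primitives of $h_\ell$ and $h_{\ell'}$ are again supported in $[-2,2]$, so we get $\gamma^{-1}\delta_j^4(\gamma\rho)^{-2}$, as stated. The integral vanishes unless the two strips meet in the support of $\chi$, in which case the two cells have distance $O(1+T\gamma)$. As $(1+|n|)^{-3}$ is summable over $\Z^2$, Schur's test gives \eqref{orth}.

\subsection{Proof of (b)}
Take $T=1/\delta_j$. There are $O(1)$ discs, and a cell has $d$-diameter $O(\delta_j)$. By \eqref{orth} and \eqref{ball},
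\[
\int_\cC|g_j/\delta_j|^2\ll U^4V^4\big((2^j\mu)^{-1}+U^{-2}+\delta_j\big).
\]
Now use \eqref{tele} and Minkowski's inequality.

\subsection{Proof of (a)}
Fix $z\in\cB$. For each value of $\lfloor T\theta\rfloor$, the lines with $|\ell(z)|\le2\delta_j$ occupy $O(1)$ cells. Hence the lines which are alone in their cell contribute at most $C_1T$ to $|g_j(z)|$, for an absolute constant $C_1$. To the remaining lines we apply \eqref{orth}; for them it suffices to count pairs of distinct lines on the right.

Two lines in the same cell have distance $O(1/T)$, and the set $\{|\ell|\le\delta_j,\ |\ell'|\le6\delta_j\}$ has area $\gg\delta_j\rho$ within distance $4\rho$ of $z_\cB$. Summing over $\cB$ and using \eqref{overlap} and \eqref{energy}, we obtain
\begin{equation}\label{weak}
\text{area}\{z\in\cC:|g_j|>2C_1T\}\ll\frac{\delta_j^2}{T^2}\sum_{0<d(\ell,\ell')\ll1/T}\frac1{d(\ell,\ell')}\ll4^j\mu^2\Big(\frac1{T^3}+\frac{\log V}{T^2U^2}\Big).
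\end{equation}
Let $J\ge0$ be minimal with $\delta_J>cV^{-2}$. If $j<J$ and $T=1/\delta_j$, then every line is alone in its cell, so $|g_j|\le C_1/\delta_j$. For $j<J$ the final bound in \eqref{weak} is therefore valid for all $T\ge1$.

By \eqref{fixu} we have $f_{\delta_J}\ll U^2(1+\delta_JV^2)\ll2^J\mu$ on $\cC$. So if $C_0$ is large and $f_\delta(z)>r$, then \eqref{tele} shows that $|g_j(z)|>2^{9j/10}r/40$ for some $j<J$. In particular $J\ge1$, so that $2^J\ll U^2/\mu$. We apply \eqref{weak} with $T=2^{9j/10}r/(80C_1)\ge1$ and sum over $j$. The area in question is
\[
\ll\frac{\mu^2}{r^3}+\frac{\mu^2}{r^2}\Big(\frac{U^2}{\mu}\Big)^{1/5}\frac{\log V}{U^2}\ll\frac{\mu^2}{r^3}+\frac1U . \qed
\]

\section{Proof of Theorem \ref{thm2}}

From now on $L=\log N$ and $\gamma(s)=2^s-s-1$. The letters $p,q$ denote positive integers unless they are said to be prime. The minimum defining $\kappa$ is attained at $s_0=1.83\ldots$, and
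\begin{equation}\label{kappa}
\kappa(s_0-1)=2\gamma(s_0)+1,\qquad\kappa=2^{s_0+1}\log2-2 .
\end{equation}

\subsection{Two tools}
Let $\HD(n)=\max_u\#\{d\mid n: e^u<d\le e^{u+1}\}$ be the Erd\H os--Hooley function. It satisfies $\HD(m)\le\HD(mn)\le\tau(n)\HD(m)$. By \cite{KT} and \cite{HT1} respectively, we have for fixed $s\ge1$
\begin{equation}\label{hooley}
\sum_{n\le x}\HD(n)\ll x(\log\log x)^{11/4},\qquad\sum_{n\le x}\HD(n)^s\ll x(\log x)^{\gamma(s)+\eps}\qquad(x\ge3).
\end{equation}

Next we quote \cite[Corollary 1]{BC}, which sharpens a theorem of Duke, Friedlander and Iwaniec. For $j=1,2$ let $f_j$ be smooth and supported on $m\asymp U_j$ with $f_j^{(k)}\ll_kU_j^{-k}$, and let $a_j$ be any sequence supported on $n\asymp V_j$, where $U_1V_2\asymp U_2V_1$. Then for $h\ne0$,
\begin{multline}\label{det}
\sum_{m_1n_2-m_2n_1=h}f_1(m_1)f_2(m_2)a_1(n_1)a_2(n_2)\\
=\sum_{(n_1,n_2)\mid h}\frac{(n_1,n_2)}{n_1n_2}a_1(n_1)a_2(n_2)\int_\R f_1\Big(\frac{x+h}{n_2}\Big)f_2\Big(\frac x{n_1}\Big)dx\\
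+O\big(\|a_1\|_2\|a_2\|_2(V_1V_2)^{7/20}(V_1+V_2)^{1/4+\eps}(U_1U_2)^\eps\big).
\end{multline}
We shall apply this to $qp'-q'p=h$, with all four variables of size $N^{1+o(1)}$ and coefficients of size at most $N^{o(1)}$. We take $q=dm_1$, $q'=d'm_2$, $n_1=d'p$ and $n_2=dp'$ with $d,d'\le N^{1/1000}$. The error term, summed over $d$ and $d'$, is then $O(N^{1.96})$.

\subsection{The case $A>\kappa$}
For $1\le j\le4$ let $I_j\subseteq[M_j,2M_j]$ be intervals, where
\[
N^{1/2}L^{-2}\ll M_j\ll N^{1/2},\qquad X:=M_1M_2\asymp M_3M_4\gg NL^{-2}.
\]
Consider the map $t\mapsto\log(t_3t_4/t_1t_2)$ on $I_1\times\dots\times I_4$. Let $\sigma$ be the image of the counting measure on the integer points whose coordinates have prescribed parities, and let $\sigma_0$ be the image of $1/16$ times Lebesgue measure.

\begin{prop}\label{prop4}
Let $A>\kappa$. For all $\beta\in\R$ outside a set of measure $O(L^{-1-c})$ we have, simultaneously for all $\rho\gg L^A/(NX)$,
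\[
(\sigma-\sigma_0)([\beta-\rho,\beta+\rho])\ll\rho NX(\log L)^{-6}.
\]
\end{prop}

We prove this in Section \ref{sec5}, and deduce the first half of Theorem \ref{thm2} now. Let $\alpha$ be irrational and lie in a fixed compact subset of $(0,\infty)$. The exceptional sets below have measure $O(L^{-1-c})$ and can be chosen to depend only on the dyadic interval containing $N$. By the Borel--Cantelli lemma we may ignore them.

As in \cite{BR}, attach to a pair of eigenvalues with $m_1\ge m_2$ the vector $t=(m_1-m_2,m_1+m_2,n_2-n_1,n_2+n_1)$. Pairs with gap at most $\Delta$ and with $t_1=0$ or $t_3\le0$ exist only if $\Delta\gg1$, and then there are $O(\sqrt N)$ of them. Put $c_\alpha=4\sqrt\alpha/\pi$, and let $\cT(N,\Delta)$ be the set of $t\in\R_{>0}^4$ with
\[
\alpha(t_2\pm t_1)^2+(t_4\mp t_3)^2\le4c_\alpha N,\qquad|\alpha t_1t_2-t_3t_4|\le c_\alpha\Delta .
\]
We must count its integer points with $t_1\equiv t_2$, $t_3\equiv t_4\pmod2$ and $t_1<t_2$, $t_3\le t_4$. The region is symmetric in $t_1,t_2$ and in $t_3,t_4$. Returning to the variables $m_j,n_j$ and using polar coordinates, we find that its volume is $(16+o(1))N\Delta$. The part with $t_1t_2\le NL^{-2}$ has volume $o(N\Delta)$.

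For dyadic $X\le NL^{-2}$ there are $O(X^2\log^2(N/X))$ quadruples with $t_j\ll\sqrt N$ and $t_1t_2\asymp t_3t_4\asymp X$. Those in $\cT(N,\Delta)$ satisfy $|\alpha-t_3t_4/t_1t_2|\ll\Delta/X$. By the Hardy--Littlewood maximal inequality, their number is at most $N\Delta(X/N)^{1/4}$ for every $\Delta$, unless $\alpha$ lies in a set of measure $O((X/N)^{3/4}\log^2(N/X))$. These measures add up to $O(L^{-4/3})$, so we may discard the points with $t_1t_2\le NL^{-2}$. The same argument disposes of the $O(N^{3/2})$ remaining quadruples with $t_1=t_2$ or $t_3=t_4$. We can then drop the ordering conditions and divide by $4$.

Cut each axis at the powers of $1+\eps$. The remaining part of $\cT(N,\Delta)$ meets $O_\eps((\log L)^4)$ boxes. In each of them it is contained in a slab $|\log\alpha-\log(t_3t_4/t_1t_2)|\le\rho$ with $\rho=(1+O(\eps))c_\alpha\Delta/(\alpha X)$, and the union of these slabs lies in $\cT((1+C\eps)N,(1+C\eps)\Delta)$. By Proposition \ref{prop4}, the number of integer points in this union satisfying the congruences is a quarter of its volume, up to $o(N\Delta)$. This gives an upper bound, and dividing $N$ and $\Delta$ by $1+C\eps$ gives a matching lower bound. Hence $P(\alpha,N,[0,\Delta])=(1+O(\eps))\Delta$ for large $N$, as required.

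\subsection{The case $A<\kappa$}
Put $a_1(\lambda)=2(\lambda\log\lambda-\lambda+1)-1$ and $a_2(\lambda)=2\lambda\log2-2$. By \eqref{kappa}, both equal $\kappa$ at $\lambda=2^{s_0}<4$. Moreover $a_1(2)<0$, and $a_1'>a_2'$ for $\lambda>2$. We can therefore choose $2<\lambda<4$ and $A_1,A_2>0$ with
\[
a_1(\lambda)<A_1<A<A_2<a_2(\lambda).
\]
Let $\mathcal E$ be the set of $\alpha>0$ with the following property: for some $C$ and arbitrarily large $M$, there are at least $(\log M)^{A_2}$ quadruples of positive integers $t_j\le CM$ with $|\alpha t_1t_2-t_3t_4|\le C(\log M)^{A_1}/M^2$. Such a quadruple gives two eigenvalues $O(M^2)$ at distance $O((\log M)^{A_1}/M^2)$, namely those with $(m,n)=(|t_1\pm t_2|,|t_3\mp t_4|)$. (If $t_1=t_2$, first double $t_1$ and $t_3$.) Each pair of eigenvalues arises $O(1)$ times, so \eqref{fail} holds on $\mathcal E$. The set $\mathcal E$ is invariant under multiplication by positive rationals. It therefore has full measure once we show that it is not null.

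Let $\eps$ be small and $N$ large. Let $M$ run through the first $J=\lfloor L^{1-\eps}\rfloor$ powers of $2$ above $\sqrt N$. Equip the integers in $(M^2,4M^2]$ with the probability measure proportional to $b(n)=L^{1-\lambda}\lambda^{\omega(n)}$; the total mass of $b$ is $\asymp M^2$. Let $r(n)$ be the number of factorizations $n=t_1t_2$ with $M<t_j\le2M$, and put $Z(n)=Lr(n)2^{-\Omega(n)}$. By the Selberg--Delange method,
\[
\mathbb EZ\gg\frac{L^{2-\lambda}}{M^2}\sum_{M<t_1,t_2\le2M}\mu^2(t_1t_2)(\lambda/2)^{\omega(t_1t_2)}\gg1 .
\]
Any two factorizations have the form $(e_1e_2)(e_3e_4)=(e_1e_3)(e_2e_4)$ with $e_1\asymp e_4\asymp2^i$, $e_2\asymp e_3\asymp2^j$ and $2^{i+j}\asymp M$. Since $\lambda^{\omega}4^{-\Omega}\le(\lambda/4)^{\Omega}$ and $\lambda>2$, we get
\[
\mathbb EZ^2\ll L^{3-\lambda}\sum_{i,j\ge1,\ 2^{i+j}\asymp M}(ij)^{\lambda/2-2}\ll1 .
\]
Hence $Z\gg1$ with probability $\gg1$. Further, $\omega(n)\sim\lambda\log L$ with probability $1-o(1)$. The logarithm of the $N^\eta$-smooth part of $n$ has mean $O(\eta L)$, so this part exceeds $N^{1/1000}$ with probability $O(\eta)$. Fixing a small $\eta$, we obtain a set $\mathcal N_M$ of probability $\gg1$ on which
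\[
r(n)^2\ge L^{A_2},\qquad b(n)^2\le L^{a_1(\lambda)+1+\eps},\qquad b(n)\ll\sum_{d\mid n,\ d\le N^{1/1000}}\varrho_d .
\]
Here $\varrho_d=L^{1-\lambda}\mu^2(d)(\lambda-1)^{\omega(d)}$, so that $\sum_{d\le N}\varrho_d/d\ll1$. With $K=L^{A_1}$ and a large constant $G$ put
\[
S(\alpha)=\frac1{JK}\sum_M\sum_{\substack{p,q\in\mathcal N_M\\(p,q)\le G}}b(p)b(q)\mathbf 1_{|\alpha-p/q|\le K/M^4}.
\]
The probability that $g\mid n$ is $O(\lambda^{\omega(g)}/g)$, so $\int S\gg1$ if $G$ is large enough.

In $\int S^2$, equal fractions contribute $\ll L^{a_1(\lambda)+1+\eps}/(JK)\ll1$. Distinct fractions at scales $M\le M'$ contribute only if $0<|qp'-q'p|\le H$ with $H\asymp K(M'/M)^2$, and their intervals overlap in length $O(K/M'^4)$. Insert the majorant for $b(q)$ and $b(q')$ together with smooth cut-offs, and apply \eqref{det}. Since $\sum_{0<|h|\le H}D\mathbf 1_{D\mid h}\le2H$ for every $D$, the weighted number of these quadruples is $O(HM^2M'^2)$. Each pair $M,M'$ thus contributes $O(J^{-2})$, and $\int S^2\ll1$.

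Consequently $\{S>0\}$ is a subset of $[1/5,5]$ of measure $\gg1$. The limsup of these sets as $N\to\infty$ has positive measure and lies in $\mathcal E$. \qed

\section{Proof of Proposition \ref{prop4}}\label{sec5}

Fix $\kappa<A'<\min(A,3)$ and put
\[
K=L^{A'},\qquad\delta=\frac K{NX},\qquad H=L^{2.1},\qquad E=(\log L)^{1/5}.
\]
Call a function on $\R$ \emph{small} if it equals $f_1+f_2$ with $\|f_1\|_1\ll L^{-1-c}$ and $\|f_2\|_\infty\ll(\log L)^{-6}$. This holds in particular if $\|f\|_2^2\ll L^{-1-c}$. Call a quantity \emph{negligible} if it is $O_B((\log L)^{-B})$ for every $B$. For weights $w\ge0$ put
\[
S_w(\beta)=\sum_{p,q}w(p,q)\mathbf 1_{|\beta-\log(p/q)|\le\delta}.
\]
We need two results, which are proved in Sections \ref{sec6} and \ref{sec7}.

\begin{prop}\label{prop5}
{\rm (a)} Let $w(p,q)\le a(p)\HD(q)$ be supported on $p,q\asymp X$, where $0\le a\le\HD$ and $X^{-1}\sum_pa(p)$ is negligible. Then $S_w/K$ is small.

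{\rm (b)} Let $w(p,q)\le\min(\HD(p)\HD(q),L^{4/5})$ be supported on $p\asymp X/H$, $q\asymp X$ and $(p,q)\in\mathcal G$, where $\sum_{g\in\mathcal G}\tau(g)^2/g\le L^{o(1)}$. Then $\int S_w^2\le L^{o(1)}K^2/H^2$.
\end{prop}

Let $\cP$ be the set of primes with $(\log L)^2<\log p\le e^E$. A \emph{signed sum} is a linear combination with coefficients in $\{0,\pm1\}$.

\begin{prop}\label{prop6}
Choose each $p\in\cP$ independently with probability $1/p$, and let $0\le x\le e^{\sqrt E}$. With probability $1-O(e^{-cE})$, some signed sum of the logarithms of the chosen primes is within $1$ of $x$.
\end{prop}

Let $W\ge0$ be smooth, supported in $[-1,1]$ and of integral $1$. Put $W_\delta(x)=\delta^{-1}W(x/\delta)$ and $\widehat W(y)=\int W(x)e^{ixy}dx$. It suffices to show that
\begin{equation}\label{goal}
(NX)^{-1}(\sigma-\sigma_0)*W_\delta\quad\text{is small.}
\end{equation}
Indeed, the maximal function of \eqref{goal} is then $O((\log L)^{-6})$ outside a set of measure $O(L^{-1-c})$. The quantity $\sigma([\beta-\rho,\beta+\rho])$ lies between the integrals of $\sigma*W_\delta$ over the intervals of radius $\rho\pm\delta$ about $\beta$. Finally $\delta\ll\rho L^{A'-A}$, and $\sigma_0$ has density $O(X^2)$.

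\subsection{Typical factorizations}
Divide $(1,\infty)$ into \emph{slots} $\fs=(e^{\ell_\fs},e^{\ell_\fs+\xi}]$, where $\xi=e^{-E}$ and $\ell_\fs\in\xi\Z$. We round the endpoints of all ranges of primes to endpoints of slots. A set of slots in the range of $\cP$ is \emph{admissible} if it has at most $2E$ elements, one of them has $\ell_\fs\le e^{\sqrt E}$, and every $x\in[0,e^{\sqrt E}]$ is within $3$ of a signed sum of its $\ell_\fs$.

A pair $(t_3,t_4)$ is \emph{good} if for $j=3,4$ we have $t_j=m_j\prod_{\fs\in\cS_j}p_{j,\fs}$, where
\begin{itemize}
\item $\cS_j$ is admissible, $p_{j,\fs}\in\fs$ is prime, and $m_j$ has no prime factor in $\cP$;
\item the product set $m_j\prod_{\fs\in\cS_j}\fs$ lies in $I_j$, and $\HD(m_3m_4)\le L^{2/5}$.
\end{itemize}
A pair $(t_1,t_2)$ is \emph{good} if $t_1=p_0m_1$, where
\begin{itemize}
\item $p_0$ is a prime in a slot $\fs\subseteq(\exp(L^{0.7}),\exp(L^{0.9})]$, and $m_1$ has no prime factor in $(\exp(L^{0.7}),\sup\fs]$;
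\item $m_1\fs\subseteq I_1$, and $\HD(m_1t_2)\le L^{2/5}$.
\end{itemize}
These representations are unique, and the conditions involve the primes only through their slots.

The number of pairs that are not good, divided by $X$, is negligible. For the conditions on $\HD$ this follows from \eqref{hooley} with $s=1.01$, because $\gamma(1.01)<0.004$ and hence
\[
\sum_{n\ll X,\ \HD(n)>L^{2/5}}\HD(n)\le L^{-0.004}\sum_{n\ll X}\HD(n)^{1.01}\ll XL^{-c}.
\]
The conditions involving $I_j$ remove $O(E\xi M_j)$ values of $t_j$. Only $O(\xi M_j\log L)$ values have two prime factors, equal or not, in one of the relevant slots. By the sieve, $O(M_1L^{-1/5})$ values of $t_1$ have no prime factor in the range of $p_0$. Finally, by the fundamental lemma of the Kubilius model \cite[Chapter 3]{El}, the set of prime factors in $\cP$ of a random integer $t\le2M_j$ is distributed as in Proposition \ref{prop6}, up to $O(1/L)$ in total variation. In that model there are more than $2E$ primes with probability $O(e^{-cE})$, and there is none with $\log p\le e^{\sqrt E}$ with probability $O((\log L)^2e^{-\sqrt E})$. Applying Proposition \ref{prop6} to each integer $x\le e^{\sqrt E}$, we see that admissibility fails with negligible probability.

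Write $\sigma=\sigma_1+\sigma_2+\sigma_3$. Here $\sigma_1$ comes from the quadruples with both pairs good and $(m_3m_4,m_1t_2)\le L^{10}$, $\sigma_2$ from those with both pairs good and a larger common divisor, and $\sigma_3$ from the rest. With $\delta_0=N^{-1/10}$ we have
\[
(\sigma-\sigma_0)*W_\delta=(\sigma*W_{\delta_0}-\sigma_0*W_\delta)+\sum_{j=1}^3\sigma_j*(W_\delta-W_{\delta_0}).
\]
The first term is $O(X^2\delta_0)$: compare the sum with an integral, and note that the density of $\sigma_0$ has Lipschitz constant $O(X^2)$. The mass of $\sigma_2$ is at most $\sum\tau(p)\tau(q)$ over $p,q\ll X$ with $(p,q)>L^{10}$, which is $O(X^2L^{-3})$. The function $(NX)^{-1}\sigma_3*W_\delta$ is small by Proposition \ref{prop5}(a) and its mirror image. The function $(NX)^{-1}\sigma_3*W_{\delta_0}$ is pointwise negligible, since a bad pair and one more variable leave $O(\delta_0M_j)$ choices for the last variable $t_j$.

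It remains to treat $\sigma_1$. Let $F(y)=\sum(t_3t_4/t_1t_2)^{iy}$ be its Fourier transform, and apply Plancherel's theorem. The range $|y|\le N^{1/20}$ contributes $O(X^4N^{-1/20})$, as $\widehat W(\delta y)-\widehat W(\delta_0y)\ll\delta_0|y|$. We have $|\widehat W(\delta y)|\gg1$ for $|y|\le1/\delta$, and $\widehat W$ decays rapidly. So with $T=N^{2.01}$ it suffices to prove
\begin{equation}\label{L2}
\int_{N^{1/20}\le|y|\le T}|F(y)\widehat W(\delta y)|^2dy\ll(NX)^2L^{-1-c}.
\end{equation}
Put $Q_\fs(y)=\sum_{p\in\fs}p^{iy}$, summed over primes. Let $\cY$ be the set of $y$ in the range of integration such that $|Q_\fs(y)|>e^{0.755\ell_\fs}$ for some slot $\fs$ in the range of $\cP$.

\subsection{The integral outside $\cY$}
There are $\exp(O(E^2))=L^{o(1)}$ choices of $\cS_3$ and $\cS_4$, so we may fix them. Let $\cS$ be their disjoint union. For $\mathbf d\in\Z^{\cS}$ write $\ell(\mathbf d)=\sum d_\fs\ell_\fs$ and $Q^{\mathbf d}=\prod Q_\fs(y)^{d_\fs}$. The corresponding part of $F$ factors as $Q^{\mathbf 1}F_\cS$, where $F_\cS(y)=\sum(m_3m_4/t_1t_2)^{iy}$. We claim that for every $y\notin\cY$ there is $\mathbf d\in\{0,\pm1\}^\cS$ with
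\begin{equation}\label{swap}
\ell(\mathbf d)=\log H+O(1),\qquad|Q^{\mathbf 1}|\ll H^{0.755}|Q^{\mathbf 1-\mathbf d}| .
\end{equation}

Pick $\fs_0\in\cS_3$ with $\ell_0:=\ell_{\fs_0}\le e^{\sqrt E}$, and let $k=\lfloor\ell_0/\log H\rfloor$. Since $\ell_0\gg(\log L)^2$, we have $\ell_0/k=\log H+O(1)$. Let $\mathbf d_0=0$, and let $\mathbf d_k$ be the unit vector at $\fs_0$. For $0<i<k$ choose $\mathbf d_i\in\{0,\pm1\}^\cS$ with $|\ell(\mathbf d_i)-i\ell_0/k|\le3$, supported on $\cS_3$ if $k-i$ is even and on $\cS_4$ otherwise. Consecutive vectors have disjoint supports. So each difference $\mathbf d=\mathbf d_i-\mathbf d_{i-1}$ lies in $\{0,\pm1\}^\cS$ and satisfies the first condition in \eqref{swap}. We may assume $Q^{\mathbf 1}\ne0$. The product of the $k$ numbers $|Q^{\mathbf d}|$ is $|Q_{\fs_0}(y)|\le e^{0.755\ell_0}$, so one of them is $O(H^{0.755})$. This proves \eqref{swap}.

There are $L^{o(1)}$ possible $\mathbf d$. For each of them write $Q^{\mathbf 1-\mathbf d}F_\cS=\sum w(p,q)(p/q)^{iy}$. Here $q=t_1t_2\asymp X$, and $p\asymp X/H$ is the product of $m_3m_4$ and at most $8E$ primes of $\cP$. The number $p$ determines $m_3m_4$, and so
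\[
w(p,q)\le\lceil 8E\rceil!\,\HD(m_3m_4)\HD(q)\le L^{o(1)}\min(\HD(p)\HD(q),L^{4/5}).
\]
Moreover $(p,q)$ is the product of a number below $L^{10}\exp(8Ee^E)=\exp(L^{o(1)})$ and at most one prime $p_0$. Thus Proposition \ref{prop5}(b) applies. By \eqref{swap} and Plancherel's theorem, the complement of $\cY$ contributes to \eqref{L2} at most
\[
L^{o(1)}H^{1.51}\delta^{-2}K^2H^{-2}=(NX)^2L^{-1.029+o(1)}.
\]

\subsection{The integral over $\cY$}
By \cite[Lemma 8]{MR}, a sum $\sum_{P\le p\le2P}a_pp^{-1-iy}$ over primes with $|a_p|\le1$ has modulus at least $1/V$ at no more than
\[
O\Big(T^{2\log V/\log P}V^2\exp\Big(2\frac{\log T}{\log P}\log\log T\Big)\Big)
\]
points of a $1$-separated subset of $[-T,T]$. We take $P=e^{\ell_\fs}$ and $V=2P^{0.245}$. It follows that $\cY$ is covered by $T^{0.49+o(1)}$ unit intervals. The Hal\'asz--Montgomery inequality \cite[Theorem 9.6]{IK} now gives
\begin{equation}\label{halasz}
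\int_\cY\Big|\sum_{n\le x}a_nn^{iy}\Big|^2dy\ll(x+T^{0.99+o(1)})L\sum_{n\le x}|a_n|^2\ll(x+N^{1.99})L\sum_{n\le x}|a_n|^2 .
\end{equation}

Write $\mathbf 1_{n\le L^{10}}=\sum_{g\mid n}\eta_g$, where $|\eta_g|\le\tau(g)$. Sorting by the slot of $p_0$, we obtain
\[
F=\sum_\fs\overline{Q_\fs}\sum_{g\ll N}\eta_gA_g\overline{B_{\fs,g}},\qquad A_g=\sum_{g\mid m_3m_4}(t_3t_4)^{iy},\qquad B_{\fs,g}=\sum_{g\mid m_1t_2}(m_1t_2)^{iy},
\]
where the sums are subject to the conditions defining good pairs. Put $X_\fs=X^2e^{-\ell_\fs}=N^{2-o(1)}$. Then $g^{-2iy}A_gB_{\fs,g}$ is a Dirichlet polynomial of length $O(X_\fs/g^2)$ with coefficients $O(\tau(g)^C\tau(n)^C)$. By \eqref{halasz} its norm in $L^2(\cY)$ is $O(X_\fs L^C\tau(g)^C/g)$. Since $\ell_\fs\gg L^{0.7}$ and $N^{1/20}\le|y|\le T$, the Vinogradov--Korobov zero-free region gives $Q_\fs(y)\ll_Be^{\ell_\fs}L^{-B}$ for every $B$. Summing over $g$ and the $O(L)$ slots, we get $\int_\cY|F|^2\ll X^4L^{-2}$. This completes the proof of \eqref{L2}. \qed

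\section{Proof of Proposition \ref{prop5}}\label{sec6}

\subsection{A majorant}
We construct a function $\nu(q)=\sum_{d\mid q}\varrho_d\ge0$, with $\varrho_d\ll\tau(d)^C$ supported on $d\le N^{1/1000}$, such that $\nu(q)\ge\HD(q)$ for $q\le N^2$ and
\begin{equation}\label{nu}
\sum_{q\ll X}\nu(q)\ll X(\log L)^C,\qquad\sum_{q\ll X,\ g\mid q}\nu(q)^s\ll\frac XgL^{\gamma(s)+\eps}
\end{equation}
for $s\in\{1,s_0\}$ and $g\le L^{O(1)}$.

Let $Y=N^{1/3000}$ and $z=\exp(L/(\log L)^2)$. An integer is \emph{smooth} if all its prime factors are below $z$, and \emph{rough} if none is. Let $q_z$ be the smooth part of $q$. Let $\vartheta$ be the combinatorial upper bound sieve of level $Y$ for the rough numbers \cite[Lemma 6.3]{IK}. The inequality of van der Corput and Landreau \cite{La} gives $\tau(n)\le\tau^*(n):=C\sum_{d\mid n,\,d\le Y}\tau(d)^C$ for $n\le N^2$. Put
\[
\nu(q)=\tau^*(q/q_z)\sum_{\substack{e\mid q,\ e\le Y\\e\text{ smooth}}}\HD(e)\vartheta(q/e)+\tau^*(q)\sum_{\substack{e\mid q,\ Y<e\le Yz\\e\text{ smooth}}}1 .
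\]
This is a divisor sum of the required shape. If $q_z\le Y$, the first term is at least $\tau(q/q_z)\HD(q_z)\ge\HD(q)$. Otherwise the second term is at least $\tau(q)$.

We have $\log Y/\log z\gg(\log L)^2$. By the fundamental lemma, the integer-valued function $\vartheta$ equals the indicator of the rough numbers outside a set of density $O_B(L^{-B})$, for every $B$. The set where $q_z>Y$ has the same property \cite[Theorem 07]{HT2}. As $\nu\ll\tau^C$, such sets can be ignored in \eqref{nu} by Cauchy--Schwarz. For the other $q$ we have $q_z\le Y$ and $\nu(q)\ll\HD(q_z)\tau(q/q_z)^C$. For $\sqrt N\le x\le N^2$, the sum of $\tau(m)^{2C}$ over rough $m\le x$ is $\ll xL^{-1}(\log L)^{O(1)}$, by \cite[Theorem 01]{HT2}. Summing over $q_z$ with \eqref{hooley} gives \eqref{nu}.

Put $\hat\nu(k)=\sum_{k\mid d}\varrho_d/d$. Then
\begin{equation}\label{nuhat}
\hat\nu(1)\ll(\log L)^C,\qquad\hat\nu(k)\ll k^{-1+\eps}L^\eps .
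\end{equation}
The second bound is trivial for $k>L^{C/\eps}$. For smaller $k$, the average of $\nu(q)c_k(q)$ over $q\le X$ is $\varphi(k)\hat\nu(k)+O(N^{-1/2})$, where $c_k$ is the Ramanujan sum. Both bounds then follow from \eqref{nu} and $|c_k(q)|\le(k,q)$.

\subsection{The off-diagonal terms}
Let $\theta\in\{1,1/H\}$, and let $0\le a\le\HD$ be supported on $p\asymp\theta X$. Let $\phi\ge0$ be a fixed smooth function with compact support in $(0,\infty)$. Write $x=\theta q/p$, $x'=\theta q'/p'$ and $\delta_1=C\delta$. We claim that
\begin{equation}\label{off}
\sum_{\substack{p,q,p',q'\\x\ne x'}}a(p)a(p')\nu(q)\nu(q')\phi(x)\phi(x')(2\delta_1-|x-x'|)_+=\mathfrak m^2\|\phi\|_2^2+O(\theta KL^\eps),
\end{equation}
where $\mathfrak m=2\delta_1\theta^{-1}\hat\nu(1)\sum_pa(p)p$.

We have $x-x'=\theta h/(pp')$ with $h=qp'-q'p$, so $0<|h|\ll K$. To separate the variables, cut the ranges of $p,p'$ into intervals of relative length $N^{-1/100}$ and freeze $p,p'$ in the last three factors. Apply \eqref{det}, and unfreeze them in the main term. By the divisor bound the total error is $\ll\delta N^\eps(N^{1.99}+N^{0.02+1.96})$, which is acceptable. The main term is, with a similar error,
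\[
\frac{\|\phi\|_2^2}\theta\sum_{p,p'}a(p)a(p')\sum_{h\ne0}\Big(2\delta_1-\frac{\theta|h|}{pp'}\Big)_+\sum_{d,d'}\frac{\varrho_d\varrho_{d'}}{dd'}D\mathbf 1_{D\mid h},\qquad D=(dp',d'p).
\]
Since $D\mathbf 1_{D\mid h}=\sum_{k\mid D}c_k(h)$, the innermost sum equals
\[
\sum_kc_k(h)\,\hat\nu\Big(\frac k{(k,p)}\Big)\hat\nu\Big(\frac k{(k,p')}\Big).
\]
Inserting $c_k(h)=\sum_{e\mid(k,h)}e\mu(k/e)$, we find
\[
\sum_{h\ne0}c_k(h)\Big(2\delta_1-\frac{\theta|h|}{pp'}\Big)_+=\mathbf 1_{k=1}\frac{4\delta_1^2pp'}\theta+O\big(\delta\tau(k)\min(k,K)\big).
\]
The first term produces $\mathfrak m^2\|\phi\|_2^2$. By \eqref{hooley} we have $\sum_pa(p)(k,p)\ll\theta X(kL)^\eps$. So by \eqref{nuhat} the second term contributes
\[
\ll\delta\theta X^2L^\eps\sum_kk^{-2+\eps}\min(k,K)\ll\theta KL^{O(\eps)},
\]
and \eqref{off} follows.

Note also that $p/q$ has $O((p,q))$ representations with denominator $\asymp X$. For any weights $w$ supported on $q\asymp X$ we therefore have
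\begin{equation}\label{diag}
\sum_{p/q=p'/q'}w(p,q)w(p',q')\ll\sum_gg\sum_{(p,q)=g}w(p,q)^2 .
\end{equation}

\subsection{Proof of (b)}
By \eqref{diag} and \eqref{hooley}, equal fractions contribute to $\int S_w^2$ at most
\[
\delta L^{4/5+o(1)}\frac{X^2}H\sum_{g\in\mathcal G}\frac{\tau(g)^2}g\le L^{4/5+o(1)}\frac KH .
\]
For distinct fractions use \eqref{off} with $\theta=1/H$, $a=\HD$ and $\phi\ge1$ on a large enough interval. They contribute at most $L^{o(1)}(K^2/H^2+K/H)$. Since $K/H\ge L^{0.85}$, the claim follows.

\subsection{Proof of (a)}
Take $\theta=1$ and $x=e^{-\beta}$, which is $\asymp1$ on the support of $S_w$. For suitable $\phi$ we have
\[
S_w(\beta)\le S(x):=\sum_{p,q}a(p)\nu(q)\phi(q/p)\mathbf 1_{|x-q/p|\le\delta_1}.
\]
Let $S^\flat$ be the part of $S$ with $a(p)\nu(q)\le K$ and $(p,q)\le L^{B}$, where $B$ is a large constant. By \eqref{kappa} and $A'>\kappa$ we have
\begin{equation}\label{crit}
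K^{1-s_0}L^{2\gamma(s_0)+\eps}\le L^{-1-c}
\end{equation}
for small $\eps$. The terms with $(p,q)>L^B$ contribute $O(KL^{-2})$ to $\int S$, because $a,\nu\ll\tau^C$. By \eqref{hooley} and \eqref{nu}, those with $a(p)\nu(q)>K$ contribute
\[
\ll\delta K^{1-s_0}\sum_{p,q\ll X}a(p)^{s_0}\nu(q)^{s_0}\ll K^{2-s_0}L^{2\gamma(s_0)+\eps}.
\]
Hence $\|S-S^\flat\|_1\ll KL^{-1-c}$.

Summing over $q$ first gives $\int S\phi=\mathfrak m\|\phi\|_2^2+O(N^{-1/2})$, so $\int S^\flat\phi=\mathfrak m\|\phi\|_2^2+O(KL^{-1-c})$. By \eqref{diag}, \eqref{nu} and \eqref{crit}, equal fractions contribute to $\int(S^\flat)^2$
\[
\ll\delta K^{2-s_0}\sum_{g\le L^B}g\sum_{\substack{p,q\ll X\\g\mid p,\ g\mid q}}a(p)^{s_0}\nu(q)^{s_0}\ll K^{3-s_0}L^{2\gamma(s_0)+\eps}\le K^2L^{-1-c}.
\]
By positivity, distinct fractions contribute at most \eqref{off}. Finally, $\mathfrak m/K$ is negligible by \eqref{nuhat} and our hypothesis. Opening the square, we obtain $\int(S^\flat-\mathfrak m\phi)^2\ll K^2L^{-1-c}$. Thus each term in $S=(S-S^\flat)+(S^\flat-\mathfrak m\phi)+\mathfrak m\phi$ is small after division by $K$. \qed

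\section{Proof of Proposition \ref{prop6}}\label{sec7}

For $\sqrt E\le u\le E$ consider the chosen primes with $\log p\le e^u$, and let $\mathbb E_u$ denote expectation conditional on them. Let $\cA_u$ be the set of real numbers within $1$ of a signed sum of their logarithms. Let $m_u\ge2$ be its measure, and put $S_u=1+\sum\log p$. Then $\cA_u$ is symmetric, increases with $u$ and lies in $[-S_u,S_u]$. We study
\[
V_u=(e^u/m_u)^{1/20}+e^{-u}S_u .
\]

Let $h=1/100$. The set $\cA_u$ is covered by $O(m_u)$ unit intervals. So for $j=1,2$, Chebyshev's bound gives
\[
\sum_{e^u<\log p\le e^{u+h}}\frac1p\,\text{meas}\big(\cA_u\cap(\cA_u+j\log p)\big)\ll m_u^2e^{-u}.
\]
Some prime in this range is chosen with probability $1-e^{-h}+o(1)$. The probability of choosing one for which either intersection exceeds $m_u/100$ is $O(m_ue^{-u})$. For any other chosen prime, the three sets $\cA_u$ and $\cA_u\pm\log p$ cover a set of measure at least $2.9m_u$. Thus, if $m_u\le c_0e^u$ with a small constant $c_0$, then $m_{u+h}\ge2.9m_u$ with conditional probability at least $0.99h$. In this case the first term of $V_u$ is multiplied in expectation by at most
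\[
e^{h/20}\big(1-0.99h(1-2.9^{-1/20})\big)<1 .
\]
If $m_u>c_0e^u$, the first term of $V_{u+h}$ is $O(1)$. Also $\mathbb E_uS_{u+h}=S_u+O(e^u)$. Altogether $\mathbb E_uV_{u+h}\le(1-c)V_u+O(1)$. By iteration there is a constant $C_2$ such that
\begin{equation}\label{drift}
\mathbb E_uV_{u+b}\le\tfrac12V_u+C_2
\end{equation}
for all large integers $b$. Fix such a $b$ with $e^b\ge4C_2+3$.

Suppose that $V_u\le4C_2$. Then $\cA_u\cap(0,\infty)$ is a union of intervals of length at least $1$, has measure $\gg e^u$ and lies in $(0,4C_2e^u]$. Consider the pairs of primes with
\[
e^u<\log p\le2e^u,\qquad\log p'-\log p-x\in\cA_u\cap(0,\infty).
\]
They satisfy $p<p'$ and $\log p'\le e^{u+b}$, and by the prime number theorem $\sum1/(pp')\gg1$. The probability that exactly $p$ and $p'$ are chosen among the primes with logarithm in $(e^u,e^{u+b}]$ is $\gg1/(pp')$. These events are disjoint, and each of them implies $x\in\cA_{u+b}$. So $x\in\cA_{u+b}$ with conditional probability at least some constant $c_1>0$.

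Put $Z_u=(V_u+C_3)\mathbf 1_{x\notin\cA_u}$ with $C_3=6C_2/c_1$, and suppose $x\notin\cA_u$. If $V_u>4C_2$, then \eqref{drift} gives $\mathbb E_uZ_{u+b}\le\frac34V_u+C_3$. If $V_u\le4C_2$, then $\mathbb E_uZ_{u+b}\le3C_2+(1-c_1)C_3=(1-c_1/2)C_3$. In all cases $\mathbb E_uZ_{u+b}\le(1-c)Z_u$. We start from $\mathbb EZ_{\sqrt E}\ll e^{\sqrt E}$ and iterate $\lfloor(E-\sqrt E)/b\rfloor$ times. This shows that $x\notin\cA_E$ with probability $O(e^{-cE})$. \qed

\end{document}
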